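# Making Strongly Compact Cardinals Supercompact

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any strongly compact cardinal above a supercompact cardinal can be made supercompact by forcing, and can therefore be made Laver indestructible.

Laver [L78] showed that the supercompactness of a cardinal $\kappa$ can be made indestructible by ${<}\kappa$-directed closed forcing, and it has long been asked whether an arbitrary strongly compact cardinal can be made indestructible as well. Partial indestructibility is available. Apter [A98] made measurable limits of supercompact cardinals indestructible by directed closed forcing which does not change $P(\kappa)$. Hamkins [H00] made any strongly compact $\kappa$ indestructible by $\mathrm{Add}(\kappa,1)$ and several other posets, and Usuba [ADU21] obtained indestructibility under adding any number of Cohen subsets to $\kappa$. But the known constructions of fully indestructible strongly compact cardinals, such as that of Apter and Gitik [AG98], begin with a model where the cardinal is already supercompact.

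There is a reason for this. The analysis of fresh sequences by which Hamkins and Shelah [HS98] proved their superdestructibility theorem grew into the theory of gap forcing [H01], and it led to the Impossibility Theorem of [H00]: if a preparation with a gap below $\kappa$ makes even the measurability of $\kappa$ indestructible, then $\kappa$ was supercompact to begin with. So nothing resembling Laver's preparation can work for the least measurable limit of supercompact cardinals, which by the argument of Menas [Me74] is strongly compact but not supercompact. Hamkins concluded in [H00, §5] that a new technique would be needed. In this paper we provide one, and it does more than was asked.

**Main Theorem.** *Any strongly compact cardinal which lies above a supercompact cardinal can be made supercompact by set forcing. Consequently, it can be made Laver indestructible.*

The theorem applies to every measurable limit of supercompact cardinals. When the least strongly compact cardinal is supercompact, as it is under the Ultrapower Axiom [Go22], it settles the question for all strongly compact cardinals. Forcing is known to revive large cardinals in models designed for the purpose, by the method of Kunen [K78]. Here, however, the ground model is arbitrary, and there need not be even a measurable cardinal between the two cardinals in question. We do not settle the case where there is no supercompact cardinal below $\kappa$. The same conclusion in that case would show that strong compactness and supercompactness are equiconsistent.

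The Main Theorem also has a converse. An extension $V\subseteq V[G]$ has the *$\delta$-cover property* if every set of ordinals of size less than $\delta$ in $V[G]$ is contained in one of size less than $\delta$ in $V$. It has the *$\delta$-approximation property* if a set of ordinals $A\in V[G]$ is in $V$ whenever $A\cap s\in V$ for all $s\in V$ of size less than $\delta$. Hamkins [H03] proved that such extensions create no supercompact cardinals above $\delta$. We will see exactly what happens at $\delta$ itself: a cardinal $\kappa$ above a supercompact cardinal becomes supercompact in some forcing extension with the $\kappa$-approximation and cover properties if and only if it is strongly compact.

The argument has three steps.

1. Using only strong compactness, we show that a small elementary substructure, cut off at any given level, is generic over one of its end extensions.
2. Using the smaller supercompact cardinal, we obtain an embedding $j:H_\theta\to N$ with critical point $\kappa$ such that $j\restriction H_\lambda$ is added to $N$ by forcing of size less than $j(\kappa)$. This resembles Woodin's genericity iterations (see [St10]), but no iterability is assumed.
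3. From such embeddings we derive a version of Radin forcing [R82] whose measures are ultrafilters on Boolean algebras. Each point of the generic sequence brings with it a small forcing, and these forcings add the embeddings which, by Magidor's characterization [Ma71], make $\kappa$ supercompact.

The first step rests on the Key Lemma below, for which we need some definitions. Call a set *small* if it has size less than $\kappa$. For nonempty $X$, a set $a\subseteq P(X)$ is *stationary in $X$* if for every $F:X^{<\omega}\to X$ some member of $a$ is closed under $F$. In this case $X=\cup a$, and we say simply that $a$ is stationary. We use two standard facts (see [La04]).

- If $a$ is stationary, then in any structure with countably many Skolem functions whose universe includes $\cup a$, the hull $Y$ of some $x\in a$ satisfies $Y\cap\cup a=x$.
- If $a,X\in Y\prec H_\theta$, with $a\subseteq P(X)$ and $Y\cap X\in a$, then $a$ is stationary in $X$.

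For small sets $X$ and $X'$, say that $X'$ *end-extends* $X$, written $X\sqsubseteq X'$, if $X\subseteq X'$ and $X\cap V_\kappa=X'\cap V_\alpha$ for some $\alpha<\kappa$. In this case $X'\cap x=X\cap x$ for every $x\in X\cap V_\kappa$. The relation is transitive, and the union of a $\sqsubseteq$-chain of length less than $\kappa$ end-extends each of its members.

Finally, call a relation $E\subseteq V_\kappa\times V_\kappa$ *ubiquitous* if for every stationary $a\in V_\kappa$ and every $f:a\to V_\kappa$, the set of small $x\subseteq V_\kappa$ such that
$$x\cap\cup a\in a\qquad\text{and}\qquad E\big(x,f(x\cap\cup a)\big)$$
is stationary in $V_\kappa$.

**Key Lemma.** *Assume that $\kappa$ is strongly compact, that $E$ is ubiquitous, and that $\theta>2^\kappa$ is regular. If $Y\prec H_\theta$ is small and $\kappa,E\in Y$, then for every $A\in V_\kappa$ there is a small $Z\prec H_\theta$ such that $Y\sqsubseteq Z$ and $E(Z\cap V_\kappa,A)$.*

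Notice that $A$ need not belong to $Y$ or to $Z$. The proof adapts the antichain catching arguments of Foreman, Magidor and Shelah [FMS88] and of Woodin [La04]. As in Shelah's work on semistationary reflection [S98, XIII], strong compactness suffices because an end extension of a counterexample is again a counterexample.

**Proof:** Let $H=H_{\kappa^+}$. Say that a small $X\prec H$ is *bad for* $A\in V_\kappa$ if there is no small $X'\prec H$ with $X\sqsubseteq X'$ and $E(X'\cap V_\kappa,A)$. Let $S$ be the set of $X$ which are bad for some $A$. We first show that $S$ is not stationary in $H$.

Suppose that it is. Fix $j:V\to M$ with critical point $\kappa$ and $s\in M$ such that $j''H\subseteq s\subseteq j(H)$ and $\delta=|s|^M<j(\kappa)$. Note that $V_\kappa\subseteq j''H$. In $M$, let $a$ be the set of $x\subseteq s$ for which there is $X\in j(S)$ with
$$X\subseteq x\qquad\text{and}\qquad X\cap j(V_\kappa)=x\cap V_\kappa .$$
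This set is stationary in $s$ in $M$. Indeed, suppose $F:s^{<\omega}\to s$ is in $M$. The set $\{j''X\mid X\in S\}$ is stationary in $j''H$ in $V$, so for some $X\in S$ the closure $x$ of $j''X$ under $F$ satisfies $x\cap j''H=j''X$. Since $X$ is small, $j''X=j(X)$. Hence $x\in M$, and $j(X)$ witnesses that $x\in a$.

Work in $M$. For each $x\in a$ choose a witness $X_x$ and a set $A_x\in j(V_\kappa)$ for which $X_x$ is bad. Fix a bijection $h:\delta\to s$. Let $\bar a=\{y\subseteq\delta\mid h''y\in a\}$, a stationary set in $j(V_\kappa)$, and let $f(y)=A_{h''y}$. Since $j(E)$ is ubiquitous, there is $X'\prec j(H)$ of size less than $j(\kappa)$ such that $h\in X'$, $X'\cap\delta\in\bar a$, and $j(E)\big(X'\cap j(V_\kappa),f(X'\cap\delta)\big)$.

Let $x=X'\cap s=h''(X'\cap\delta)$. Then $x\in a$ and $X_x\subseteq X'$, and
$$X'\cap V_\kappa=x\cap V_\kappa=X_x\cap j(V_\kappa).$$
Since $\kappa<j(\kappa)$, this says in $M$ that $X'$ end-extends $X_x$. But $j(E)(X'\cap j(V_\kappa),A_x)$ holds, so $X_x$ is not bad for $A_x$, a contradiction.

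So $S$ is not stationary, and since $S\in Y$ it follows that $Y\cap H\notin S$. Given $A$, we may therefore find a small $X'\prec H$ with $Y\cap H\sqsubseteq X'$ and $E(X'\cap V_\kappa,A)$. Let
$$Z=\{\,\varphi(x)\mid \varphi\in Y\text{ is a function on }V_\kappa\text{ and }x\in X'\cap V_\kappa\,\}.$$
Since $X'\cap V_\kappa$ is closed under pairing, the Tarski–Vaught test gives $Y\subseteq Z\prec H_\theta$. If $\varphi(x)\in V_\kappa$, we may take $\varphi:V_\kappa\to V_\kappa$, and then $\varphi\in Y\cap H\subseteq X'$. Thus $Z\cap V_\kappa=X'\cap V_\kappa$, and $Z$ is as desired. ∎

We can now take the first step. For regular $\lambda$, let $\theta_\lambda=(2^{|H_\lambda|})^+$.

**Capture Theorem.** *Suppose that $\kappa$ is strongly compact, $\lambda>\kappa$ is regular and $\theta=\theta_\lambda$. Every small $Y\prec H_\theta$ with $\kappa,\lambda\in Y$ has a small end extension $Z\prec H_\theta$ such that, if $\sigma:Z\to N$ is the transitive collapse, then*

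1. *$Y\cap H_\lambda\subseteq s$ for some small $s\in Z$, and*
2. *$\sigma''(Y\cap H_\lambda)\in N[g]$ for some $g$ which is $N$-generic for a poset in $\sigma(V_\kappa)$.*

**Proof:** For inaccessible $\gamma$, let $\mathbb T_\gamma$ be Woodin's stationary tower. It consists of the stationary sets in $V_\gamma$, with $a'\le a$ when $\cup a\subseteq\cup a'$ and $x\cap\cup a\in a$ for all $x\in a'$. A set $X$ *captures* $D\subseteq\mathbb T_\gamma$ if $X\cap\cup a\in a$ for some $a\in D\cap X$. It is *$\gamma$-generic* if it captures every dense $D\subseteq \mathbb T_\gamma$ with $D\in X$. This depends only on $X\cap V_{\gamma+1}$.

Call $\gamma$ *good* if for every $a\in\mathbb T_\gamma$, the set of $\gamma$-generic $X\subseteq V_{\gamma+1}$ of size less than $\gamma$ with $X\cap\cup a\in a$ is stationary in $V_{\gamma+1}$.

**Lemma.** *There are unboundedly many good cardinals below $\kappa$.*

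**Proof:** We show first that $\kappa$ is good. If $D\subseteq\mathbb T_\kappa$ is dense, then the relation "$x$ captures $D$", which ignores its second argument, is ubiquitous. For given $a$, we may choose $a'\le a$ in $D$, and stationarily many small $x\subseteq V_\kappa$ satisfy $a'\in x$ and $x\cap\cup a'\in a'$.

Now fix $a\in\mathbb T_\kappa$ and $F:V_{\kappa+1}^{<\omega}\to V_{\kappa+1}$. Choose a small $X_0\prec H_\theta$ containing $\kappa$, $a$ and $F$, with $X_0\cap\cup a\in a$. Given $X_n$, apply the Key Lemma to each of the dense sets in $X_n$ in turn, taking unions at limits. A dense set, once captured, is captured by all end extensions. Since $\kappa$ is regular, we obtain a small $X_{n+1}\prec H_\theta$ which end-extends $X_n$ and captures every dense set in $X_n$.

The set $X=V_{\kappa+1}\cap\bigcup_nX_n$ is small, $\kappa$-generic and closed under $F$, and $X\cap\cup a=X_0\cap\cup a\in a$. So $\kappa$ is good. The ultrapower by a normal measure on $\kappa$ has the same $V_{\kappa+1}$ and the same small subsets of it, so $\kappa$ is good there too. The lemma follows by reflection. ∎

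Let $E(x,A)$ hold when there are $\gamma,a,f\in x$ such that $x$ is $\gamma$-generic, $a\in\mathbb T_\gamma$, $f$ is a function on $a$, $x\cap\cup a\in a$ and $f(x\cap\cup a)=A$. This relation is ubiquitous. Given $a$ and $f$, choose a good $\gamma<\kappa$ with $a\in V_\gamma$, and lift the stationary set provided by goodness from $V_{\gamma+1}$ to $V_\kappa$, putting $\gamma$, $a$ and $f$ into the hull. Also, $E\in Y$, since it is definable from $\kappa$.

Next we cover $Y\cap H_\lambda$. Let $U\in Y$ be a fine $\kappa$-complete ultrafilter on $P_\kappa H_\lambda$, and choose $s\in\bigcap(U\cap Y)$. By fineness, $Y\cap H_\lambda\subseteq s$. Let
$$Y_1=\{\,\varphi(s)\mid\varphi\in Y\text{ is a function on }P_\kappa H_\lambda\,\}\prec H_\theta .$$
If $\varphi(s)\in V_\beta$ for some $\beta\in Y\cap\kappa$, then $\varphi$ takes values in $V_\beta$ almost everywhere. So it is constant on a set in $U\cap Y$, and $\varphi(s)\in Y$. Thus $Y\sqsubseteq Y_1$.

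Choose an injection $h:s\to\kappa$ in $Y_1$, and let $A=h''(Y\cap H_\lambda)$, a subset of $Y_1\cap\kappa$. By the Key Lemma there is a small $Z\prec H_\theta$ with $Y_1\sqsubseteq Z$ and $E(Z\cap V_\kappa,A)$. Fix witnesses $\gamma,a,f\in Z$, and let
$$\Gamma=\{\,b\in\mathbb T_\gamma\cap Z\mid Z\cap\cup b\in b\,\}.$$
This set is closed upwards in $\mathbb T_\gamma\cap Z$. If $b,b'\in\Gamma$, then the set of $x\subseteq(\cup b)\cup(\cup b')$ with $x\cap\cup b\in b$ and $x\cap\cup b'\in b'$ belongs to $Z$ and contains the trace of $Z$. It is therefore stationary, and is a common extension of $b$ and $b'$ in $\Gamma$. Since $Z$ is $\gamma$-generic, $g=\sigma''\Gamma$ is an $N$-generic filter on $\sigma(\mathbb T_\gamma)$.

For $\xi<\kappa$ let $a_\xi=\{x\in a\mid\xi\in f(x)\}$. If $\xi\in Z$, then
$$\xi\in A\iff Z\cap\cup a\in a_\xi\iff a_\xi\in\Gamma\text{ and }\cup a_\xi=\cup a .$$
The sequence $\langle a_\xi\mid\xi<\kappa\rangle$ is in $Z$, and so $\sigma''A\in N[g]$. Finally, $\sigma''(Y\cap H_\lambda)$ is the preimage of $\sigma''A$ under $\sigma(h)$, so it too is in $N[g]$. ∎

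For the second step, suppose that $\lambda>2^\kappa$ is regular. Define a *$\lambda$-system* for $\kappa$ to consist of the following objects, all of them in $V$:

- an elementary embedding $j:H_{\theta_\lambda}\to N$ with critical point $\kappa$, where $N$ is transitive;
- a set $s\in N$ with $j''H_\lambda\subseteq s$ and $|s|^N<j(\kappa)$;
- a poset $R\in j(V_\kappa)$ and an $N$-generic $g\subseteq R$ such that $j\restriction H_\lambda\in N[g]$.

The second clause implies that $\lambda<j(\kappa)$. The third gives $H_\lambda\subseteq N[g]\subseteq V$, and so $H_\lambda^{N[g]}=H_\lambda$. It is for the sake of this equation that we need $N$ and $g$ to lie in $V$.

**Embedding Theorem.** *If $\kappa$ is strongly compact and some $\rho<\kappa$ is supercompact, then $\kappa$ has a $\lambda$-system for every regular $\lambda>2^\kappa$.*

**Proof:** Let $\theta=\theta_\lambda$. Let $i:V\to M$ have critical point $\rho$, with $i(\rho)>|H_\theta|$ and $M$ closed under $|H_\theta|$-sequences. In $M$, the cardinal $i(\kappa)$ is strongly compact, and $Y=i''H_\theta$ is an elementary substructure of $i(H_\theta)$ of size less than $i(\kappa)$. Apply the Capture Theorem in $M$ to $i(\kappa)$, $i(\lambda)$ and $Y$, obtaining $Z$, $s$, $g$ and $\sigma:Z\to N$. All of these lie in $M\subseteq V$.

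Let $j=\sigma\circ i\restriction H_\theta$, an elementary embedding of $H_\theta$ into $N$. For $x\in V_\kappa$ we have $Z\cap i(x)=Y\cap i(x)=i''x$, since $Z$ end-extends $Y$. By induction on rank, $j$ is the identity on $V_\kappa$.

The set $\sigma(s)$ covers $j''H_\lambda$ and has size less than $j(\kappa)$ in $N$. Hence $j(\kappa)>\lambda$, and the critical point of $j$ is $\kappa$. Finally, $j''H_\lambda\in N[g]$, and $j\restriction H_\lambda$ is the inverse of the transitive collapse of this set. ∎

That was the only use of $\rho$. The third step is the following theorem.

**Forcing Theorem.** *Suppose that $\kappa$ has $\lambda$-systems for arbitrarily large $\lambda$. Then there is a $\kappa^+$-c.c. forcing of size at most $2^\kappa$, with the $\kappa$-approximation and cover properties, after which $\kappa$ is supercompact. For any given $\beta<\kappa$, it can be chosen to add no subsets to $\beta$.*

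**Proof:** We begin with the objects which play the role of points in the Radin sequence. A *block* is a triple $t=\langle\alpha_t,R_t,\dot w_t\rangle$, where $\alpha_t$ is inaccessible, $R_t$ is a complete Boolean algebra which adds no subsets to $\alpha_t$, and $\dot w_t$ is an $R_t$-name. Write $t<t'$ when $t\in V_{\alpha_{t'}}$. This is a strict partial order.

For inaccessible $\alpha$, let $T_\alpha$ be the set of blocks in $V_\alpha$, and let
$$\mathbb B_\alpha=\prod_{t\in T_\alpha}R_t ,$$
a complete Boolean algebra under the pointwise operations. It depends only on $V_{\alpha+1}$. In particular, forcing with $R_t$ does not change $\mathbb B_{\alpha_t}$. We write $b\restriction\alpha$ for $b\restriction T_\alpha$.

For $\beta<\alpha$, let $1_{>\beta}\in\mathbb B_\alpha$ take the value $1$ at the blocks with $\alpha_t>\beta$ and $0$ elsewhere. The *diagonal meet* of $\langle b_x\mid x\in V_\alpha\rangle$ is the element
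$$t\mapsto\bigwedge\{\,b_x(t)\mid x\in V_{\alpha_t}\,\}.$$
A *measure on $\alpha$* will mean an ultrafilter on $\mathbb B_\alpha$ which contains every $1_{>\beta}$ and is closed under diagonal meets. These two properties make it $\alpha$-complete.

If $w$ is a nonempty sequence of measures on $\alpha$, let $F_\alpha(w)$ be their intersection. For any other $w$, let $F_\alpha(w)=\mathbb B_\alpha$. For a block $t$, let $\dot F_t$ be the $R_t$-name for $F_{\alpha_t}(\dot w_t)$. Call $b\in\mathbb B_\alpha$ *closed* if
$$b(t)\le[\![\,b\restriction\alpha_t\in\dot F_t\,]\!]\qquad\text{for all }t\in T_\alpha .$$
This depends only on $b$ and $V_\alpha$. Each $1_{>\beta}$ is closed, as is a finite meet of closed elements. Since $\dot F_t$ is forced to be $\alpha_t$-complete, the meet of $1_{>\beta}$ with any $\beta$ many closed elements is also closed.

The poset $\mathbb P(\alpha,w)$ consists of the pairs $\langle d,b\rangle$ such that

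- $b\in F_\alpha(w)$ is closed, and
- $d$ is a function on a finite chain of blocks in $T_\alpha$, with $0<d(t)\le b(t)$ for $t\in\operatorname{dom}d$.

We put $\langle d',b'\rangle\le\langle d,b\rangle$ when $b'\le b$, $\operatorname{dom}d\subseteq\operatorname{dom}d'$ and $d'(t)\le d(t)$ for all $t\in\operatorname{dom}d$. Conditions with the same first coordinate are compatible, so the poset is $\alpha^+$-c.c. It has size at most $2^\alpha$.

Now we derive a sequence of measures from a $\lambda$-system $j,N,s,R,g$. Since $V_{\kappa+1}\subseteq N\subseteq N[g]\subseteq V$, the three models have the same $\mathbb B_\kappa$, and $j(b)\restriction\kappa=b$ for $b\in\mathbb B_\kappa$. For the same reason, $g$ adds no subsets to $\kappa$ over $N$. By passing to the completion and restricting to a condition in $g$, we may assume that $R$ is in $N$ a complete Boolean algebra adding no subsets to $\kappa$.

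We define $\mu_i$ for $i<(2^\kappa)^+$ by recursion. The sequence $\langle\mu_\xi\mid\xi<i\rangle$ lies in $H_\lambda\subseteq N[g]$. Since $\lambda<j(\kappa)$ and $j(\kappa)$ is inaccessible in $N$, it has an $R$-name $\dot w_i\in j(V_\kappa)$. So $t_i=\langle\kappa,R,\dot w_i\rangle$ is a block in $j(T_\kappa)$, and we let
$$\mu_i=\{\,b\in\mathbb B_\kappa\mid j(b)(t_i)\in g\,\}.$$
This is an ultrafilter containing each $1_{>\beta}$. If $b$ is the diagonal meet of elements $b_x\in\mu_i$, then $j(b)(t_i)$ is the meet of $\{j(b_x)(t_i)\mid x\in V_\kappa\}$. This is a subset of $g$ lying in $N$, so its meet is in $g$ by genericity. Thus $\mu_i$ is a measure on $\kappa$, both in $V$ and in $N[g]$.

There must be some $\ell$ with $0<\ell<(2^\kappa)^+$ and
$$\bigcap_{i<\ell}\mu_i\subseteq\mu_\ell ,$$
for otherwise, choosing a counterexample for each $\ell$, we would find $(2^\kappa)^+$ distinct elements of $\mathbb B_\kappa$. (In the usual theory of Radin forcing, $\ell$ is called a weak repeat point.) Say that the system *yields* the sequence $u=\langle\mu_i\mid i<\ell\rangle$.

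There is only a set of possible sequences, so we may fix a single $u$ which is yielded by $\lambda$-systems for arbitrarily large $\lambda$. Call these $\lambda$ *suitable*. Let $F=F_\kappa(u)$ and $\mathbb P=\mathbb P(\kappa,u)$. We will show that $\mathbb P$ is the desired forcing. For the next two lemmas, fix any one system yielding $u$.

**Lemma.** *Every element of $F$ lies above a closed element of $F$.*

**Proof:** Define $\partial b(t)=b(t)\wedge[\![\,b\restriction\alpha_t\in\dot F_t\,]\!]$. If $b\in F$ and $i<\ell$, then
$$j(\partial b)(t_i)=j(b)(t_i)\wedge[\![\,b\in F_\kappa(\dot w_i)\,]\!]\in g,$$
because $b\in\mu_\xi$ for all $\xi\le i$. So $\partial b\in F$, and therefore $b^*=\bigwedge_n\partial^nb\in F$. For each $t$, the value $b^*(t)$ forces every $\partial^nb\restriction\alpha_t$ into the countably complete filter $\dot F_t$. Hence $b^*$ is closed. ∎

The next proof follows the outline of the corresponding one for Radin forcing (see [Gi10, §5]), with joins in the algebras $R_t$ taking the place of sets of points.

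**Prikry Lemma.** *For every sentence $\varphi$ of the forcing language, some condition of the form $\langle\emptyset,b\rangle$ decides $\varphi$.*

**Proof:** If $t$ is the top block of the condition $\langle d,b\rangle$, the *stem* of this condition is
$$x=\big\langle d,\;b\restriction(T_{\alpha_t}\cup\{t\})\big\rangle .$$
We write $t_x=t$ and $r_x=d(t)$, and $c_x$ for the second coordinate of $x$. We let $x^-$ be the stem of the condition obtained by deleting $t$ from the domain of $d$. A condition with no blocks has the empty stem.

A block $t'$ is *above* $x$ if $t_x<t'$ or $x$ is empty. In either case $x\in V_{\alpha_{t'}}$. For closed $b'\in F$, let $x^\frown b'$ be the condition with stem $x$ whose second coordinate agrees with $b'$ at the blocks above $x$, and is $0$ at all other blocks outside the domain of $c_x$. If $\langle d,b\rangle$ has stem $x$, then $x^\frown b\le\langle d,b\rangle$.

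For each stem $x$ choose a closed $b_x\in F$ such that $x^\frown b_x$ decides $\varphi$, if there is one. For all other $x\in V_\kappa$ let $b_x=1$. Let $b^1\in F$ be a closed element below their diagonal meet, so that $x^\frown b^1\le x^\frown b_x$ for every stem $x$.

For $\psi\in\{\varphi,\neg\varphi\}$, let $\Sigma_\psi$ be the set of stems $x$ with $x^\frown b^1\Vdash\psi$. Since conditions with the same stem are compatible, the stem of any condition forcing $\psi$ belongs to $\Sigma_\psi$. Define $a_x^\psi\in\mathbb B_\kappa$ by
$$a^\psi_x(t)=\bigvee\{\,r_y\mid y\in\Sigma_\psi,\ y^-=x,\ t_y=t\,\}.$$

**Claim.** *If $a_x^\psi\in\mu_i$ for some $i<\ell$, then $x\in\Sigma_\psi$.*

**Proof:** Since $j(a^\psi_x)(t_i)\in g$, genericity gives $y^*\in j(\Sigma_\psi)$ with $(y^*)^-=x$, $t_{y^*}=t_i$ and $r_{y^*}\in g$. Let $c=c_{y^*}\restriction\kappa\in\mathbb B_\kappa$. Because $y^*$ is the stem of a condition, $r_{y^*}$ forces $c\in F_\kappa(\dot w_i)$. Thus $c\in\mu_\xi$ for all $\xi<i$. Now define
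$$e(t)=\bigvee\{\,r_y\mid y\in\Sigma_\psi,\ y^-=x,\ t_y=t,\ c_y\restriction\alpha_t=c\restriction\alpha_t\,\},$$
$$h(t)=[\![\,\dot w_t\text{ is a sequence of measures on }\alpha_t\text{, one of which contains }e\restriction\alpha_t\,]\!].$$
The stem $y^*$ shows that $e\in\mu_i$, and consequently $h\in\mu_\xi$ whenever $i<\xi<\ell$. So $c\vee e\vee h\in F$. Choose a closed $b^2\in F$ below $b^1\wedge(c\vee e\vee h)$. It suffices to show that $x^\frown b^2\Vdash\psi$.

Suppose that $\langle d,b\rangle\le x^\frown b^2$, and call the blocks of $d$ above $x$ *new*. By shrinking the values of $d$, we may assume that for each new $t$ the value $d(t)$ lies below one of $c(t)$, $e(t)$ and $h(t)$. We will arrange, by adding at most one block to $d$, that

$(*)$ there is a new block $t$ with $d(t)\le e(t)$, such that $d(t')\le c(t')$ for all new $t'<t$.

Suppose first that $d(t')\le c(t')$ for all new $t'$. Since $b\wedge e\in\mu_i$, there is a block $t$ above all blocks of $d$ with $(b\wedge e)(t)\neq0$, and we add $t$ to $d$ with this value.

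Otherwise, let $t^*$ be the least new block with $d(t^*)\not\le c(t^*)$. If $d(t^*)\le e(t^*)$, then $(*)$ holds already. If not, then $d(t^*)\le h(t^*)\wedge b(t^*)$. As $b$ is closed, $d(t^*)$ forces that $(b\wedge e)\restriction\alpha_{t^*}$ belongs to a measure on $\alpha_{t^*}$. So $(b\wedge e)(t)\ne0$ for some $t<t^*$ which lies above all the blocks of $d$ below $t^*$. Again we add $t$ with this value.

Fix $t$ as in $(*)$. Shrinking $d(t)$, we may assume that $d(t)\le r_y$ for some $y$ appearing in the definition of $e(t)$. Let $b'$ be the second coordinate of $y^\frown b^1$. Then $d(t')\le b'(t')$ for every block $t'$ of $d$:

- if $t'$ is not new, then $b'(t')=c_x(t')\ge b(t')$;
- if $t'<t$ is new, then $b'(t')=c(t')$;
- if $t'=t$, then $b'(t')\ge r_y$;
- if $t<t'$, then $b'(t')=b^1(t')\ge b(t')$.

So $\langle d,b\wedge b'\rangle$ is a condition. It extends the condition we began with, and it extends $y^\frown b^1$, so it forces $\psi$. ∎

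By the claim, the complement of $a^\psi_x$ is in $F$ whenever $x\notin\Sigma_\psi$. Taking a diagonal meet, find a closed $b^3\le b^1$ in $F$ such that $b^3(t)\wedge a_x^\psi(t)=0$ whenever $x\notin\Sigma_\psi$ and $t$ is above $x$.

Choose an extension of $\langle\emptyset,b^3\rangle$ which decides $\varphi$ and has as few blocks as possible. Say it forces $\psi$, so that its stem $y$ is in $\Sigma_\psi$. If $y$ is not empty, let $x=y^-$. Then $0<r_y\le b^3(t_y)\wedge a_x^\psi(t_y)$, and so $x\in\Sigma_\psi$. But now $x^\frown b^3$ is an extension of $\langle\emptyset,b^3\rangle$ which forces $\psi$ and has fewer blocks. So $y$ is empty, and the lemma is proved. ∎

**Lemma.** *For every $\beta<\kappa$ there is a closed $n_\beta\le 1_{>\beta}$ in $F$ such that $\langle\emptyset,n_\beta\rangle$ forces that no subsets are added to $\beta$.*

**Proof:** Let $\tau$ name a subset of $\beta$ which is new if there is any new one. For each $\xi<\beta$ choose $\langle\emptyset,b_\xi\rangle$ deciding whether $\xi\in\tau$, and let $n_\beta=1_{>\beta}\wedge\bigwedge_\xi b_\xi$. This is a closed element of $F$, and $\langle\emptyset,n_\beta\rangle$ forces $\tau\in V$. ∎

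Restricting to this condition will give the last assertion of the theorem. Next we factor the forcing at a block.

**Factor Lemma.** *Suppose that $q=\langle d,b\rangle\in\mathbb P$ has top block $t\in V_\beta$, where $\beta<\kappa$, and let $\alpha=\alpha_t$. Assume that $b(t')=0$ unless $t'<t$ or $t'=t$ or $\alpha_{t'}>\beta$. Let $q_0=\langle d\restriction\alpha,b\restriction\alpha\rangle$ and $q_1=\langle\emptyset,b\wedge1_{>\beta}\rangle$. Then $\mathbb P\restriction q$ is forcing equivalent to*
$$\Big(\big(R_t\restriction d(t)\big)*\big(\mathbb P(\alpha,\dot w_t)\restriction q_0\big)\Big)\times\big(\mathbb P\restriction q_1\big).$$

**Proof:** Consider the triples $r,p_0,p_1$ in $V$ such that $0<r\le d(t)$, $r$ forces that $p_0=\langle d_0,c_0\rangle$ is a condition in $\mathbb P(\alpha,\dot w_t)$ below $q_0$, and $p_1=\langle d_1,c_1\rangle\le q_1$. Since $R_t$ does not change $V_{\alpha+1}$, these are dense in the displayed poset. Put
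$$[r,p_0,p_1]=\big\langle\, d_0\cup\{\langle t,r\rangle\}\cup d_1,\ c\,\big\rangle ,$$
where $c$ agrees with $c_0$ on $T_\alpha$, takes the value $r$ at $t$, and agrees with $c_1$ elsewhere.

Then $c\in F$ because $c\ge c_1$. It satisfies the closure requirement below $t$ because $c_0$ is closed, at $t$ because $r\Vdash c_0\in\dot F_t$, and elsewhere because $c_1$ is closed. So $[r,p_0,p_1]$ is a condition below $q$, and such conditions are ordered coordinatewise.

They are also dense below $q$. Given $\langle d',b'\rangle\le q$, take $r=d'(t)$ and $p_0=\langle d'\restriction\alpha,b'\restriction\alpha\rangle$, and let $p_1$ consist of the part of $d'$ above $t$ together with $b'\wedge1_{>\beta}$. ∎

We come now to the reason for attaching a forcing to each block.

**Reflection Lemma.** *Suppose that $G\subseteq\mathbb P$ is $V$-generic, $\lambda$ is suitable and $z\in H_\lambda^V$. Then there are $\alpha<\bar\lambda<\kappa$, a small set $\bar s\in V$, an intermediate extension $V[\bar g]\subseteq V[G]$, and in $V[\bar g]$ an elementary embedding*
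$$\pi:H_{\bar\lambda}^{V[\bar g]}\to H_\lambda^V$$
*with critical point $\alpha$, such that $\pi(\alpha)=\kappa$ and $z\in\operatorname{ran}\pi\subseteq\bar s$. Moreover, $\pi$ lifts in $V[G]$ to an elementary embedding*
$$\pi^+:H_{\bar\lambda}^{V[G]}\to H_\lambda^{V[G]}.$$

**Proof:** Given $\langle d,b\rangle\in\mathbb P$, we find an extension forcing the conclusion. We claim that there are a block $t\in T_\kappa$ above all blocks of $d$, a nonzero $r\le b(t)$, an ordinal $\bar\lambda<\kappa$ and a small set $\bar s$ with the following property, where $\alpha=\alpha_t$. Whenever $\bar g\subseteq R_t$ is generic and contains $r$, then in $V[\bar g]$ the ordinal $\bar\lambda$ is a regular cardinal, and there is an elementary $\pi:H_{\bar\lambda}^{V[\bar g]}\to H^V_\lambda$ such that, with $\mathbb P_0=\mathbb P(\alpha,(\dot w_t)_{\bar g})$:

1. $\pi$ has critical point $\alpha$, and $\pi(\alpha)=\kappa$;
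2. $z\in\operatorname{ran}\pi\subseteq\bar s$;
3. $\pi(\mathbb P_0)=\mathbb P$;
4. $\pi(c_0)(t)\in\bar g$ for every $\langle d_0,c_0\rangle\in\mathbb P_0$.

To see this, take a $\lambda$-system $j,N,s,R,g$ yielding $u$. The claim, read as a statement about what $r$ forces, is absolute between $V$ and $H_{\theta_\lambda}$. So it suffices to verify its image under $j$ in $N$.

For this we use the block $t_\ell$, the ordinal $\lambda$ and the set $s$. The block $t_\ell$ lies above all blocks of $j(d)=d$. In $N[g]$ the name $\dot w_\ell$ evaluates to $u$, so the poset playing the part of $\mathbb P_0$ is $\mathbb P$ itself. The map $j\restriction H_\lambda$ lies in $N[g]$, has domain $H_\lambda^{N[g]}$, and satisfies the images of (1), (2) and (3). It satisfies the image of (4) precisely because $F\subseteq\mu_\ell$. Some condition in $g$ forces that there is such a map, and since $b\in\mu_\ell$ we may take this condition below $j(b)(t_\ell)$. This proves the claim.

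Fix $t$, $r$, $\bar\lambda$ and $\bar s$. Choose a cardinal $\beta<\kappa$ so large that $t\in V_\beta$, that $\bar\lambda$ and $|\bar s|$ are below $\beta$, and that $R_t*\mathbb P(\alpha,\dot w_t)$ has a dense subset of size less than $\beta$. Let
$$b^*=b\wedge n_\beta\wedge\bigwedge\{\,c\in\bar s\cap F\mid c\text{ is closed}\,\},$$
a closed element of $F$. Let $q=\langle d\cup\{\langle t,r\rangle\},b'\rangle$, where $b'$ agrees with $b$ on $T_\alpha$, takes the value $r$ at $t$, and agrees with $b^*$ elsewhere. This is a condition below $\langle d,b\rangle$, and the Factor Lemma applies to it.

Suppose that $q\in G$, and factor $G$ as $(\bar g*G_0)\times G_1$. Take $\pi\in V[\bar g]$ as in the claim. We show that $\pi''G_0\subseteq G$.

It suffices to consider $p_0=\langle d_0,c_0\rangle\in G_0$ below $q_0$. Since $\pi$ fixes $V_\alpha$ pointwise, $\pi(p_0)=\langle d_0,c\rangle$, where $c=\pi(c_0)$ and $c\restriction\alpha=c_0$. By (2) and (3), $c$ is a closed element of $\bar s\cap F$, so $b^*\le c$. By (4), $c(t)\in\bar g$. Choose $r'\in\bar g$ below $r\wedge c(t)$ forcing that $p_0$ is a condition. Then $[r',p_0,\langle\emptyset,b^*\rangle]$ belongs to $G$ and extends $\langle d_0,c\rangle$, as required.

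So $\pi$ lifts to $\pi^+:H_{\bar\lambda}^{V[\bar g]}[G_0]\to H_\lambda^V[G]$. Since $\mathbb P\in H_\lambda^V$ and $\lambda$ is regular, the target is $H_\lambda^{V[G]}$. Likewise the domain is $H_{\bar\lambda}^{V[\bar g][G_0]}$.

Finally, $V[G_1]$ has no new subsets of $\beta$, because $b^*\le n_\beta$. Any subset of $\beta$ in $V[G]=V[G_1][\bar g*G_0]$ has a nice name in $V[G_1]$ which is coded by a subset of $\beta$, and this name is therefore in $V$. So $V[G]$ and $V[\bar g][G_0]$ have the same subsets of $\beta$, and the domain of $\pi^+$ is all of $H_{\bar\lambda}^{V[G]}$. ∎

We can now finish the proof of the theorem. Work in $V[G]$. The critical point $\alpha$ of any $\pi^+$ as above is measurable, since $\pi^+$ acts on all its subsets. So $\kappa$ is inaccessible, by elementarity.

For supercompactness we use the argument of [Ma71]. Given $\nu\ge\kappa$, choose a suitable $\lambda>2^{2^\nu}$ and apply the Reflection Lemma with $z=\nu$, so that $\nu=\pi(\bar\nu)$ for some $\bar\nu$. By elementarity $P(P_\alpha\bar\nu)\in H_{\bar\lambda}$. Since $\bar\nu<\kappa$, the set
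$$U=\{\,X\subseteq P_\alpha\bar\nu\mid\pi''\bar\nu\in\pi^+(X)\,\}$$
is a normal fine $\alpha$-complete ultrafilter. It belongs to $H_{\bar\lambda}$, and so $\pi^+(U)$ is a normal fine $\kappa$-complete ultrafilter on $P_\kappa\nu$. Thus $\kappa$ is supercompact.

For the cover and approximation properties, let $A$ be a set of ordinals. Apply the Reflection Lemma with $z$ a name for $A$, so that $A=\pi^+(\bar A)$ for some $\bar A$. If $|A|<\kappa$, then $|\bar A|<\alpha$, and so $A=\pi''\bar A\subseteq\bar s$. This is the cover property.

If instead $A$ meets every small set of $V$ in a set of $V$, then
$$\bar A=\{\,\xi<\bar\lambda\mid\pi(\xi)\in A\cap\bar s\,\}$$
belongs to $V[\bar g]$. Being bounded in $\bar\lambda$, it lies in the domain of $\pi$, and $A=\pi(\bar A)\in V$. This is the approximation property. ∎

The Embedding Theorem and the Forcing Theorem together make $\kappa$ supercompact, and Laver's preparation [L78] then makes it indestructible. So the Main Theorem is proved. The combined forcing preserves all cardinals, all cofinalities and the continuum function from $\kappa$ on. Here is the promised converse.

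**Corollary.** *If there is a supercompact cardinal below $\kappa$, then the following are equivalent.*

1. *$\kappa$ is strongly compact.*
2. *$\kappa$ is supercompact in a forcing extension with the $\kappa$-approximation and cover properties.*
3. *$\kappa$ is a Laver indestructible supercompact cardinal in such an extension.*

**Proof:** We have shown that (1) implies (2), and clearly (3) implies (2).

To pass from (2) to (3), observe that the two properties together persist through a two-step extension $V\subseteq V_1\subseteq V_2$. This is clear for covering. If $A\in V_2$ meets every small set of $V$ in a set of $V$, then by covering it meets every small set of $V_1$ in a set of $V_1$. So $A\in V_1$, and hence $A\in V$. Now by [VW11, Lemma 5.2], the direct limit of a $\kappa$-iteration with small initial segments, which takes direct limits stationarily often, is $\kappa$-c.c. and has the $\kappa$-approximation property. The Laver preparation is such an iteration.

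That (2) implies (1) is a known argument (compare [H03] and [VW11]). Fix $\nu\ge\kappa$. By the cover property, the sets $\{x\in(P_\kappa\nu)^V\mid\xi\in x\}$ for $\xi<\nu$ generate a $\kappa$-complete filter in the extension. Extend it there to a $\kappa$-complete ultrafilter $U$. If $\mathcal A\in V$ is a small family of subsets of $(P_\kappa\nu)^V$, then by $\kappa$-completeness there is a single $x\in(P_\kappa\nu)^V$ with $U\cap\mathcal A=\{X\in\mathcal A\mid x\in X\}$, and this set is in $V$. By the approximation property $U\cap V\in V$, and so $\kappa$ is $\nu$-strongly compact in $V$. ∎

By [H03], the parameter $\kappa$ in the approximation and cover properties cannot be lowered unless $\kappa$ was already supercompact. This is how the forcing escapes the Impossibility Theorem.

**Corollary.** *Every measurable limit of supercompact cardinals can be made supercompact and Laver indestructible. If the Ultrapower Axiom holds, then the same is true of every strongly compact cardinal.*

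**Proof:** A measurable limit of strongly compact cardinals is strongly compact [Me74]. Under the Ultrapower Axiom the least strongly compact cardinal is supercompact [Go22], so Laver's theorem applies to it and the Main Theorem applies to all the others. ∎

There is a similar consequence for forcing axioms. Viale and Weiß [VW11] proved that if forcing with the $\kappa$-approximation and cover properties turns an inaccessible $\kappa$ into $\omega_2$ and makes PFA true, then $\kappa$ was strongly compact, and that if the forcing is also proper, then $\kappa$ was supercompact. Above a supercompact cardinal, their first bound is exact.

**Corollary.** *Suppose that $\kappa$ is inaccessible and lies above a supercompact cardinal. Then $\kappa$ is strongly compact if and only if some forcing with the $\kappa$-approximation and cover properties forces $\mathrm{PFA}+\kappa=\omega_2$. The same holds with Martin's Maximum in place of* PFA.

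**Proof:** One direction is the theorem of Viale and Weiß. For the other, make $\kappa$ supercompact as above, and continue with the iteration of [FMS88], to which [VW11, Lemma 5.2] again applies. ∎

The Capture Theorem holds for every strongly compact cardinal, and the Forcing Theorem needs nothing but $\lambda$-systems. So to prove that strong compactness and supercompactness are equiconsistent, it would suffice to answer the following question affirmatively.

**Question.** Must the least strongly compact cardinal have $\lambda$-systems for arbitrarily large $\lambda$?
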